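\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cs}{\mathfrak{s}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\title[Supersingular hyperelliptic curves]{A sublinear bound for the moduli of supersingular hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
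We prove that in any fixed odd characteristic, the locus of supersingular hyperelliptic curves of genus $g$ has dimension $o(g)$. As a consequence, hyperelliptic curves whose first Newton slope is close to $\frac12$ depend on at most $\eta g+O(1)$ moduli, with $\eta$ as small as we like.
\end{abstract}

\subjclass[2020]{11G20, 14H10, 14H40}
\keywords{Newton polygons, supersingular curves, hyperelliptic curves, stable reduction}

\maketitle

\section{Introduction}

This paper is about the way the hyperelliptic locus $\HH_g$ meets the Newton strata of the space of principally polarized abelian varieties in characteristic $p$. The smallest stratum is the supersingular one. Its codimension is about $g^2/4$ \cite{lo}, whereas $\HH_g$ has dimension $2g-1$, so that a count of parameters gives no information on the locus $\HH_g^{ss}$ of smooth supersingular hyperelliptic curves when $g$ is large. Following Oort \cite{oo}, one would like to know
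\begin{itemize}
\item for which $g$ and $p$ the locus $\HH_g^{ss}$ is non empty;
\item how large its dimension can be.
\end{itemize}
We are concerned with the second question, for fixed $p$ and growing $g$.

\medskip

We first review earlier work. In characteristic $2$, Scholten and Zhu \cite{sz} show that $\HH_g^{ss}$ is empty for $g=2^n-1\geq 3$, and that it has dimension at most $g-2$ for $g\geq 3$. Blache \cite{bl} extends their nonexistence theorem to $p$-cyclic coverings of the line, by computing the first vertex of a generic Newton polygon. In the other direction, van der Geer and van der Vlugt \cite{vv} give families with $n$ moduli in genus $2^n$.

In odd characteristic, the locus of $p$-rank zero in $\HH_g$ has dimension $g-1$ by Glass and Pries \cite{gp}. Oort \cite{oo} shows that $\HH_3^{ss}$ has dimension one, and Achter and Pries \cite{ap} deduce that $\dim\HH_g^{ss}\leq g-2$ for $g\geq 3$. This is the best published bound valid for all odd $p$ that we know of. The dimension is unbounded: for $A$ a separable additive polynomial of degree $p^n$, the curves $y^2=A(x)$ are supersingular, since their Frobenius eigenvalues are quadratic Gauss sums up to roots of unity, and they have $n-1$ moduli. Recently Urbanik and Yang \cite{uy} have obtained strong restrictions on families of supersingular curves when $g$ is fixed and $p$ is large. Their method is a comparison with characteristic zero, and it does not apply when $p$ is fixed.

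\medskip

Thus the known upper bounds are linear in $g$, and the known examples are logarithmic. Here we rule out linear growth. We prove in Theorem \ref{mainth} that for every odd prime $p$ there is a constant $c_p$ such that
$$\dim \HH_g^{ss}\leq c_p\,\frac{g}{(\log\log g)^{1/6}},\qquad g\geq 3.$$
We do not reach the logarithmic bound that the examples suggest, and we do not treat the case $p=2$.

\medskip

The proof does not compute any Hasse polynomial. To a supersingular curve with jacobian $J$ we attach the euclidean space $V=\Hom(J,E)\otimes\R$, where $E$ is a supersingular elliptic curve. Each node of a degeneration of the curve splits $V$ into two orthogonal subspaces, and we count the subspaces obtained in this way. On the one hand, $p$-adic cohomology and B\'ezout's theorem show that there are at most $p^{O(g^2)}$ of them. On the other hand, they satisfy an identity of degree four, which forces them to be well spread in $V$. If the number of moduli were proportional to $g$, we could apply this identity at many different scales, and produce more than $\exp(Ag^2)$ subspaces for any constant $A$.

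Degeneration to the boundary is a classical tool for the $p$-rank strata \cite{fg}, \cite{gp}, \cite{ap}. Our identity comes from the divisor of a resultant, in the same way as the relation of Cornalba and Harris \cite{ch} comes from the divisor of the discriminant. We use Kapranov's projective model for configurations of points on a line \cite{kap}, and the language of clusters from \cite{ddmm}.

\medskip

Section 2 collects standard facts on stable reduction. In section 3 we prove the quartic identity, a lemma that cuts a curve in two while losing only one modulus, and the upper bound for the number of subspaces. Section 4 contains the proof of the main theorem, and section 5 an application to the first slope.

\section{Stable reduction}

In the whole paper $p$ is an odd prime, $k=\overline{\F}_p$, and $E$ is a supersingular elliptic curve over $k$. We write $P_Y$ for the orthogonal projection on a subspace $Y$ of a euclidean space.

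\medskip

By a {\it curve} we mean a smooth double covering $C$ of the projective line, of genus $g\geq 1$, over an algebraically closed extension $K$ of $k$. We call its $2g+2$ ramification points Weierstrass points. The {\it number of moduli} $m(C)\leq 2g-1$ is the transcendence degree over $k$ of the field generated by their cross ratios. The dimension of a closed subset of $\HH_g$ is the largest value of $m(C)$ on its geometric points.

Valuations of $K$ are trivial on $k$, and of any rank. A valuation determines a stable reduction of the line with its $2g+2$ marked points, and an admissible double covering of it, that we call a {\it reduction} of $C$. Assume that $C$ has $p$-rank zero. Then every reduction has $p$-rank zero, and is of compact type (see \cite{ap}). Each node divides the Weierstrass points into two odd sets and is fixed by the involution. Each irreducible component is again a curve in our sense, over the residue field; its Weierstrass points are its nodes and the reductions of the Weierstrass points of $C$ that lie on it. By composition of valuations, a reduction of one of the components gives a finer reduction of $C$.

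Each node separates a reduction into two connected parts, which we call {\it limbs}. The limbs {\it of a component} $C'$ are those which lie beyond the nodes of $C'$. A limb contains at least three Weierstrass points of $C$. Therefore
\begin{equation}
\label{third}
\text{if $g(C')\geq g(C)/3$, some Weierstrass point of $C$ reduces to a point of $C'$.}
\end{equation}

\medskip

Now let $C$ be supersingular, with jacobian $J$. Choose a Weierstrass point $\infty$, the {\it base point}, and use it to embed $C$ in $J$. For $\varphi\in\Hom(J,E)$, let $|\varphi|^2$ be the degree of the induced map $C\to E$. This is a positive definite quadratic form, independent of the base point. We set
$$V(C):=\Hom(J,E)\otimes\R,\qquad N(C):=\dim V(C)=4g.$$
Consider a reduction with components $C_i$. Over the valuation ring, $J$ extends to an abelian scheme with special fiber $\prod J(C_i)$. The Abel--Jacobi map extends to the stable model since it is of compact type, and homomorphisms extend as well \cite[I.2.7]{fc}. Specialization preserves degrees, so that it gives an orthogonal decomposition
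$$V(C)=\bigoplus_i V(C_i).$$
It is compatible with composition of valuations. The {\it space} of a limb is the sum of the $V(C_i)$ over its components.

\medskip

Once the base point is chosen, we write
$$C:\ y^2=\prod_{i=1}^{2g+1}(x-x_i),\qquad x_1=0,\ x_2=1.$$
Let $F\subset K$ be a finite extension of $k(x_3,\dots,x_{2g+1})$ over which all elements of $\Hom(J,E)$ are defined. Let $S$ be the normalization in $F$ of the closure of the point $(x_2:\dots:x_{2g+1})$ in $\PP^{2g-1}_k$. It is a normal projective variety of dimension $m(C)$. Degrees on $S$ are taken with respect to $\OO(1)$, and $S_j$ is the open set where the $j$-th coordinate does not vanish.

In the reduction at a valuation $v$, the {\it top} component is the one containing $\infty$. A {\it cluster} is a limb that does not contain $\infty$; we identify it with the set $\cs$ of indices $i$ such that $x_i$ reduces to it. Its space $V_\cs$ has dimension $2(\#\cs-1)$. The maximal clusters are the limbs of the top component. If $\xi\in S$ is the center of $v$, the distinct values of the $x_i$ at $\xi$ give the finite Weierstrass points of the top component. In particular the number of moduli of this component is the dimension of the closure of $\xi$.

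Assume that $v$ is real valued on $F$. Set $d_v:=\min v(x_i-x_j)$, and let $d_\cs$ be the same minimum over $i,j\in\cs$. The {\it length} $\ell_\cs>0$ of $\cs$ is $d_\cs-d_v$ if $\cs$ is maximal, and $d_\cs-d_{\cs'}$ otherwise, where $\cs'$ is the smallest cluster strictly containing $\cs$.

\section{Three tools}

In this section $C$ is a supersingular curve with a base point.

\subsection{A quartic identity}

Fix two points $e,e'\in E(k)$, not killed by $2$, with $e'\neq\pm e$. For $\varphi\neq 0$ in $\Hom(J,E)$, let $\alpha$ (resp. $\alpha'$) run through the $x$-coordinates of the points of the divisor $\varphi^*e$ (resp. $\varphi^*e'$) of $C$, with multiplicities. We define
$$Q_\varphi(X):=\prod_\alpha (X-\alpha)\in F[X],\qquad R_\varphi:=\prod_{\alpha,\alpha'}(\alpha-\alpha')\in F.$$
For a valuation $v$ which is real on $F$, we define a quartic form on $V(C)$ by
$$q_v(z):=\sum_{\cs}\ell_\cs\,|P_{V_\cs}z|^4,$$
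the sum being over all clusters.

\begin{lemma}
\label{cloud}
With these notations,
\begin{itemize}
\item[i/] we have $R_\varphi\neq 0$, and $v(R_\varphi)=|\varphi|^4d_v+q_v(\varphi)$ for any $v$ which is real on $F$;
\item[ii/] for any valuation with center $\xi\in S$, the space of the maximal cluster containing $i$ (zero if there is none) depends only on $\xi$. If we denote it by $V_i(\xi)$, then $V_i(\xi)\subset V_i(\xi')$ whenever $\xi'$ is a specialization of $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider any reduction. The map $\varphi$ extends to the stable model, and it transforms the involution into $-1$. Hence it sends the nodes, the Weierstrass points and the contracted components into $E[2]$. Thus the points of $\varphi^*e$ reduce to smooth points which are not Weierstrass points, and exactly $|P_{V(C_i)}\varphi|^2$ of them reduce to the component $C_i$. The same holds for $e'$. Since $e'\neq\pm e$, no $\alpha$ has the same reduction as an $\alpha'$ on the stable marked line.

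It follows that $\alpha\neq\alpha'$, and that $v(\alpha-\alpha')$ is the sum of $d_v$ and of the lengths of the clusters to which both points reduce. For a given cluster $\cs$ there are $|P_{V_\cs}\varphi|^4$ such pairs. This gives i/.

If $v$ is centered in $S_j$, we have $v(\alpha)\geq v(x_j)$ for all $\alpha$. As $S$ is normal, the polynomial $\prod_\alpha(X-\alpha/x_j)$ has regular coefficients on $S_j$. Evaluate it at the center $\xi$. From the above, the multiplicity of $x_i/x_j$ as a root is $|P_Y\varphi|^2$, where $Y$ is the space in ii/. So the quadratic form $|P_Y\,\cdot\,|^2$ depends only on $\xi$, and it can only increase under specialization. An inequality between two orthogonal projections implies an inclusion between their images, and we get ii/.
\end{proof}

For each prime divisor $H$ of $S$ we extend the order along $H$ to a valuation of $K$, and we denote by $q_H$ the associated form. All but finitely many of the $q_H$ are zero.

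\begin{proposition}
\label{quartic}
Assume $m(C)\geq 1$.
\begin{itemize}
\item[i/] We have $\sum_H\deg H\cdot q_H(z)=\deg S\cdot|z|^4$ for all $z\in V(C)$.
\item[ii/] For any $v$ which is real on $F$, the form $q_v$ is a linear combination of the $q_H$ with nonnegative coefficients.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{cloud} i/, $R_\varphi$ defines a section of $\OO(|\varphi|^4)$ with divisor $\sum_Hq_H(\varphi)H$. Taking degrees, we obtain i/ on the lattice $\Hom(J,E)$, and thus everywhere.

The $q_H$ are integer valued on this lattice, so that they generate a rational polyhedral cone in the space of quartic forms. By duality, it is enough to show that a rational linear form $\Lambda$ which is nonnegative on all the $q_H$ is nonnegative on $q_v$. Up to a positive multiple, we can write $\Lambda(q)=\sum n_\varphi q(\varphi)$ with integers $n_\varphi$. Set $R:=\prod R_\varphi^{n_\varphi}$ and $w:=\sum n_\varphi|\varphi|^4$, and choose $j$ such that $S_j$ contains the center of $v$. The function $R/x_j^w$ has order $\Lambda(q_H)\geq0$ along each prime divisor $H$ of $S_j$. It is regular on $S_j$ by normality, so that $\Lambda(q_v)=v(R/x_j^w)\geq 0$.
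\end{proof}

\begin{definition}
A {\rm boundary vector} of $C$ is a pair $(C',u)$, where $C'$ is a component of a reduction of $C$ with $m(C')=m(C)-1$, and $u$ is a unit vector in the space of a limb of $C'$.
\end{definition}

For instance, take for $C'$ the top component at a prime divisor $H$, and for $u$ a unit vector in the space of any cluster at $H$. We denote by $\gamma_Y$ a standard gaussian vector in a subspace $Y$.

\begin{corollary}
\label{design}
Assume $m(C)\geq 1$, and set $N=N(C)$.
\begin{itemize}
\item[i/] There is a random boundary vector $(C',u)$, with $C'$ a top component, such that for any $z\in V(C)$
$$\Prob\left(\langle u,z\rangle^2\geq \frac{|z|^2}{2N}\right)\geq\frac1{12}.$$
\item[ii/] Let $\Psi$ be a quartic form on $V(C)$. Assume that $\sum_\cs\ell_\cs\,\Ex\,\Psi(\gamma_{V_\cs})>0$ for the clusters of some valuation which is real on $F$. Then $\Psi(u)>0$ for some boundary vector $(C',u)$.
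\end{itemize}
\end{corollary}

\begin{proof}
For $u$ uniform on the unit sphere of $Y$, the mean of $\langle u,z\rangle^4$ is a positive multiple of $|P_Yz|^4$. From Proposition \ref{quartic} i/, a suitable mixture of the uniform measures attached to the clusters at the divisors $H$ satisfies $\Ex\langle u,z\rangle^4=c|z|^4$. Applying the laplacian twice, we find $c=\frac{3}{N(N+2)}$ and $\Ex\langle u,z\rangle^2=\frac{|z|^2}{N}$. Now i/ is the Paley--Zygmund inequality.

We have $\Ex\langle\gamma_Y,z\rangle^4=3|P_Yz|^4$, and the fourth powers of linear forms span the quartic forms. Thus there is a linear form $\Lambda$ on the space of quartic forms that sends $|P_Y\,\cdot\,|^4$ to $\Ex\,\Psi(\gamma_Y)$ for every $Y$. The hypothesis is $\Lambda(q_v)>0$. By Proposition \ref{quartic} ii/, we have $\Lambda(q_H)>0$ for some $H$, and $\Psi$ takes a positive value on the space of some cluster at $H$.
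\end{proof}

\subsection{Cutting a curve in two}

\begin{definition}
A {\rm cut} of $C$ consists of a valuation which is discrete on $F$, and of a maximal cluster $\cs$, with the following property: if $C^+$ is the top component and $C^-$ is the component of $\cs$ that meets $C^+$, then
$$m(C^+)+m(C^-)\geq m(C)-1.$$
The {\rm space} of the cut is $V_\cs$.
\end{definition}

\begin{lemma}
\label{cut}
\begin{itemize}
\item[i/] Consider a valuation with center $\xi$ and top component $C'$. Let $I$ be a set of at least two indices, and assume that the $x_i$, $i\in I$, take $h\leq m(C')+1$ distinct values at $\xi$. Then there is a cut with $I\subset\cs$, whose space contains $V_i(\xi)$ for all $i\in I$, and such that
$$m(C')-h+1\leq m(C^+)\leq m(C)-1.$$
\item[ii/] Given a cut and an integer $0\leq\mu\leq m(C^+)$, there is a cut whose space contains that of the first one, and whose top component has $\mu$ moduli.
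\end{itemize}
\end{lemma}

\begin{proof}
On the closure of $\xi$, the equality of the $x_i$, $i\in I$, is given by $h-1$ linear equations. It holds at some point $\xi'$ whose closure has dimension at least $m(C')-h+1$. Let $\cs\supset I$ be the set of all indices for which $x_i$ takes this common value at $\xi'$. Let $\mathcal{I}$ be the ideal sheaf on $S$ generated by the $x_i-x_j$, $i,j\in\cs$, and $T\neq S$ an irreducible component of its zero locus that contains $\xi'$.

On the normalized blow up of $\mathcal{I}$, the inverse image of the zero locus is a Cartier divisor. One of its components $D$ maps onto $T$, and we consider the order along $D$. Its center $\zeta$ is the generic point of $T$, so that $m(C^+)=\dim T$ satisfies the required inequalities. Since $\xi'\in T$, the set $\cs$ is a maximal cluster at $\zeta$. For $i\in I$, Lemma \ref{cloud} ii/ shows that $V_i(\xi')$ contains both $V_i(\xi)$ and $V_i(\zeta)$. But $V_i(\zeta)$ and $V_i(\xi')$ have the same dimension $2(\#\cs-1)$, so that they are equal.

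The variety $D$ has dimension $m(C)-1$, and it is finite over its image in $T\times\PP^{\#\cs-2}$. The second projection records the configuration of the $x_i$, $i\in\cs$, up to affine transformations; its image has dimension $m(C^-)$. Hence $m(C)-1\leq m(C^+)+m(C^-)$, which proves i/.

To get ii/, as long as $m(C^+)>\mu$ we apply i/ to the union of $\cs$ and one more index, with $h=2$. At each step the cluster grows strictly, and $m(C^+)$ decreases by at most one. So the process stops with $m(C^+)=\mu$.
\end{proof}

\begin{remark}
\label{prank}
The assertions of Lemma \ref{cut} about clusters and numbers of moduli do not involve $V(C)$. They hold with the same proof for any curve of $p$-rank zero.
\end{remark}

\subsection{Counting the limbs}

Here the implied constants are absolute. Let $U\subset\mathbb{A}^{2g-1}$ be the space of the $(x_3,\dots,x_{2g+1})$ such that $f:=\prod_{i=1}^{2g+1}(x-x_i)$ is separable, where $x_1=0$ and $x_2=1$.

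\begin{lemma}
\label{degree}
The irreducible components of the supersingular locus in $U$ have degree at most $p^{O(g^2)}$.
\end{lemma}

\begin{proof}
Let $W$ be the ring of Witt vectors of $k$. Take a point of $U(k)$, and lift its coordinates to their Teichm\"uller representatives. The forms $x^i\,dx/y$, $0\leq i<2g$, span a lattice $L_0$ in the first $p$-adic cohomology group of the curve \cite{ke}. Let $\Phi$ be the Frobenius, and
$$L_n:=\sum_{j=0}^np^{-j}\Phi^{2j}L_0.$$
The curve is supersingular if and only if $L_{2g}=L_{2g-1}$. Indeed, this equality implies that all slopes are at least $\frac12$, and the converse is \cite[Proposition 2.17]{rz}.

For $q=p^{2j}$ with $j\leq 2g$, set $f_q:=\prod(x^q-x_i^q)$. We have
$$\Phi^{2j}\left(\frac{x^i\,dx}{y}\right)=q\,x^{qi+q-1}\sum_{l\geq0}\binom{-1/2}{l}\frac{(f_q-f^q)^l\,dx}{y^{q(2l+1)}}.$$
The term of index $l$ is divisible by $p^l$, and its poles have order $O(gq(l+1))$. By Kedlaya's estimates \cite[Lemmas 2 and 3]{ke}, when we express such a form in the basis above, we lose a number of $p$-adic digits which is logarithmic in the order of the poles, that is $O(g+\log(l+1))$. So there is an integer $a=O(g)$ such that $p^aL_0\subset p^aL_n\subset L_0$ for $n\leq 2g$, and $L_n$ does not change if we truncate the series at some $l=O(g)$.

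Kedlaya's reduction of the truncated series can be done with the $x_i$ as indeterminates. It takes $p^{O(g)}$ steps. Each step raises the degree in the $x_i$ by $g^{O(1)}$, and divides at most by an integer and by the discriminant of $f$. We multiply by a power of the discriminant, which is a unit at our point. Then $p^aL_n$ is spanned by the columns of the value of a matrix $M_n$ with $2g$ rows, whose entries are polynomials over $\Q$ of degree at most $\delta=p^{O(g)}$. These polynomials take integral values at all Teichm\"uller points of $U$, so that their coefficients are $p$-integral.

We now compute the elementary divisors of $M_n$. Say that a Witt vector $(w_0,w_1,\dots)$ over $\F_p[x_3,\dots,x_{2g+1}]$ has weight at most $\delta$ if $\deg w_i\leq p^i\delta$ for all $i$. This property is stable under sums, and weights add under products. Substituting Teichm\"uller lifts for the variables, we view the entries of $M_n$ as Witt vectors of weight at most $\delta$. At a given point of $U(k)$, we look at the components $w_0$ of the entries.
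\begin{itemize}
\item If one of them does not vanish, we use this entry as a pivot, and we replace the matrix by that of the $2\times2$ minors containing the pivot. We lose one row, and the weight is at most doubled.
\item If they all vanish, we replace each entry by $(w_1,w_2,\dots)$. At our point this divides the elementary divisors by $p$. The weight is at most multiplied by $p$.
\end{itemize}
The process ends after at most $2g$ steps of the first kind and $a$ steps of the second. Thus there is a finite set of polynomials, of degree at most $2^{2g}p^a\delta=p^{O(g)}$, such that we know whether a point is supersingular as soon as we know which of them vanish there.

Let $Z$ be a component of the supersingular locus. Consider those of our polynomials that vanish on $Z$, and a component $Z'\supset Z$ of their common zero locus. The same polynomials vanish at the general points of $Z$ and of $Z'$. So the general point of $Z'$ is supersingular, and $Z$ is dense in $Z'$. We conclude by B\'ezout's theorem.
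\end{proof}

\begin{proposition}
\label{count}
The spaces of the limbs of all reductions of $C$ form a set of at most $p^{O(g^2)}$ subspaces of $V(C)$.
\end{proposition}

\begin{proof}
Identify $U$ with $M_{0,2g+2}$, and let $Z$ be a component of the supersingular locus containing the point defined by $C$. Let $X$ be the normalization of the closure of $Z$ in $\overline{M}_{0,2g+2}$, taken in the field of definition of the $4$-torsion of the generic jacobian. This extension has degree at most $4^{4g^2}$, and all homomorphisms to $E$ are defined over it \cite{si}. Since all degenerations are of compact type, the jacobian with its level structure extends to an abelian scheme over $X$, and the homomorphisms extend too. Thus every point of $X$ gives an orthogonal decomposition of one and the same euclidean space. Lifting $C$ to a point of $X(K)$, we identify this space with $V(C)$. The decomposition given by a valuation is then the one at its center on $X$.

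Consider the locus in $X$ where the stable marked line has a given dual tree. On each irreducible component of this locus the decomposition is constant, since the components of the generic curve specialize to those of the other fibers. So we have to count these irreducible components.

Embed $\overline{M}_{0,2g+2}$ in a product of projective lines by all cross ratios \cite{ghp}, and then in a projective space by the Segre map. The coordinates are polynomials of degree $g^{O(1)}$ in the $x_i$. By Lemma \ref{degree}, the degree of $X$ is at most $4^{4g^2}g^{O(g)}p^{O(g^2)}=p^{O(g^2)}$. The locus with a given tree is open in a linear section of $X$, since the tree is determined by the list of the cross ratios equal to $0$, $1$ or $\infty$. It has at most $\deg X$ irreducible components. Finally there are $g^{O(g)}$ trees, each with fewer than $2g$ limbs.
\end{proof}

\section{The dimension of the supersingular locus}

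In this section all curves are supersingular. Set $\lambda(N):=(\log\log N)^{1/6}$ for $N\geq4$. We assume that the ratio $m(C)\lambda(N(C))/N(C)$ is unbounded, and we shall contradict Proposition \ref{count}.

Under this assumption there are curves $C_*$, with $G:=N(C_*)$ arbitrarily large, for which the ratio is at least one and is maximal among the curves with $N(C)\leq G$. From now on $G$ is large enough in terms of $p$. We set
$$\rho:=\frac{m(C_*)}{G},\qquad\text{so that}\quad \frac1{\lambda(G)}\leq\rho\leq\frac12,$$
and we define the {\it defect} of a curve as $\delta(C):=\rho N(C)-m(C)$. Note that $\delta(C_*)=0$.

\begin{lemma}
\label{defect}
There is a number $1\leq\omega=O(G/\log G)$ such that, for any curve $C$ with $N(C)\leq G$,
\begin{itemize}
\item[i/] we have $\delta(C)\geq 1-\omega$;
\item[ii/] for any cut of $C$, we have $\delta(C^\pm)\leq\delta(C)+\omega$ and
$$0\leq N(C)-N(C^+)-N(C^-)\leq\frac{\delta(C)+2\omega}{\rho}.$$
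\end{itemize}
\end{lemma}

\begin{proof}
Write $N:=N(C)=Ge^{-t}$. If $t\geq\log\log G$, we have $m(C)\leq G/\log G$. Otherwise $\lambda(G)/\lambda(N)=1+O(t/\log G)$. Since $Nt\leq G$, we get
$$m(C)\leq\rho N\lambda(G)/\lambda(N)=\rho N+O(G/\log G),$$
and i/ follows. From the definition of a cut,
$$\delta(C^+)+\delta(C^-)+\rho\left(N(C)-N(C^+)-N(C^-)\right)\leq\delta(C)+1.$$
We obtain ii/ by applying i/ to $C^+$ and $C^-$.
\end{proof}

Let $A\geq1$ be a constant depending only on $p$, to be chosen at the end. We shall use the parameters
$$\kappa:=\frac{\rho^2}{1000},\qquad\tau:=\frac{\kappa}{8},\qquad n:=\left\lceil A\rho^{-5}\log\frac1\rho\right\rceil,\qquad\Delta:=\frac{G}{\sqrt{\log G}}.$$
From the lower bound on $\rho$ we have $n\log(1/\tau)=o(\log\log G)$. Hence
\begin{equation}
\label{sizes}
\tau^{-n}=(\log G)^{o(1)},\qquad n^2\omega/\rho=o(\Delta).
\end{equation}

Our first step is to cut off a small part of a curve at random, in such a way that a given vector is very unlikely to lie close to it.

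\begin{lemma}
\label{erosion}
Let $C$ be a curve with a base point, such that $G/3\leq N(C)\leq G$ and $\delta(C)\leq n\omega$. Let $0<b\leq G/5$. There is a random cut of $C$ such that, if $B$ denotes the orthogonal complement of its space in $V(C)$,
\begin{itemize}
\item[i/] we always have $\dim B=b+O(n\omega/\rho)$ and $N(C^-)=N(C)-b+O(n\omega/\rho)$;
\item[ii/] for any $z\neq0$ in $V(C)$, we have $\Prob\left(|P_Bz|^2\geq(1-\kappa)|z|^2\right)\leq e^{-\kappa G}$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $r:=\lceil\rho^2G/10\rceil$, which is less than $m(C)$. Starting from $C_0:=C$, we let $(C_j,u_j)$ be the random boundary vector of $C_{j-1}$ given by Corollary \ref{design} i/, for $1\leq j\leq r$. By composition, $C_r$ is the top component of a reduction of $C$, and $m(C_r)=m(C)-r$.

Let $z_j$ be the projection of $z$ on $V(C_j)$. The vector $u_j$ lies in $V(C_{j-1})$ and is orthogonal to $V(C_j)$, so that $|z_j|^2\leq|z_{j-1}|^2-\langle u_j,z_{j-1}\rangle^2$. Given the previous choices, we thus have $|z_j|^2\leq(1-\frac1{2G})|z_{j-1}|^2$ with probability at least $\frac1{12}$. By Chernoff's bound, this happens at least $r/24$ times, except with probability $e^{-r/96}\leq e^{-\kappa G}$. In that case
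$$|z_r|^2\leq e^{-\rho^2/480}|z|^2<(1-\kappa)|z|^2.$$
So ii/ holds for any cut such that $B\subset V(C_r)$.

Let $h$ be the number of limbs of $C_r$. From Lemma \ref{defect} i/,
$$4h\leq N(C)-N(C_r)\leq\frac{r+\delta(C)+\omega}{\rho}.$$
We apply Lemma \ref{cut} i/ to the union of these limbs. We get a cut whose space contains the orthogonal complement of $V(C_r)$, with
$$m(C^+)\geq m(C)-r-h\geq\rho G\left(\frac13-\frac1{20}-\frac1{40}\right)-O(n\omega/\rho)\geq\frac{\rho G}{5}.$$
By Lemma \ref{cut} ii/, we can enlarge its space until $m(C^+)=\lfloor\rho b\rfloor$. Then $N(C^+)=b+O(n\omega/\rho)$ by Lemma \ref{defect}. Since $N(C^+)\leq\dim B\leq N(C)-N(C^-)$, the same lemma gives i/.
\end{proof}

The next step is the heart of the proof. The curve $C^-$ above has kept almost all the moduli of $C$, so that we can repeat the construction $n$ times and multiply the probabilities. We then find a single boundary vector that remembers all $n$ steps.

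\begin{proposition}
\label{spread}
Let $C$ be a curve with $G/2\leq N(C)\leq G$ and $\delta(C)\leq\omega$. There is a random boundary vector $(C',u)$ of $C$ such that, for any $z\in V(C)$,
$$\Prob\left(|u-z|\leq\tau^{n+1}\right)\leq e^{-\kappa nG}.$$
\end{proposition}

\begin{proof}
Set $C_0:=C$, with any base point. For $1\leq i\leq n$, we apply Lemma \ref{erosion} to $C_{i-1}$ with $b=\tau^iG$. We denote by $B_i\subset V(C_{i-1})$ the subspace $B$, and by $C_i$ the component $C^-$. The base point of $C_i$ is the node where it meets $C^+$. The hypotheses of the lemma are satisfied at each step, since $\delta(C_{i-1})\leq i\omega$ and, by (\ref{sizes}),
$$\dim B_i=\tau^iG+o(\Delta/n),\qquad N(C_i)=N(C)-\sum_{j\leq i}\tau^jG+o(\Delta)\geq\frac G3.$$
The spaces $B_1,\dots,B_i,V(C_i)$ are pairwise orthogonal.

\medskip

We first gather the $B_i$ in a single component. In the composite reduction of $C$, the space of the limb of $C_n$ at its base point contains all the $B_i$. By (\ref{third}) we can choose a new base point for $C$, for which $C_n$ is the top component. Apply Lemma \ref{cut} i/ to the limb above, with $h=1$. We get a cut of $C$ whose space $Y$ contains the $B_i$, and such that $m(C^+)\geq m(C_n)$. By Lemma \ref{defect} we have $N(C^+)\geq N(C_n)-o(\Delta)$. So $\bigoplus B_i$ has codimension $o(\Delta)$ in $Y$. By the same lemma, $R:=V(C^-)$ has codimension $o(\Delta)$ in $Y$ as well.

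Set $d:=\dim R\geq\tau G/2$, $\varepsilon:=(\log G)^{-1/8}$, and
$$\beta_i:=\frac{\Tr(P_{B_i}P_R)}{d},\qquad b_i:=\frac{\tau^i}{\tau+\dots+\tau^n}.$$
From these estimates and (\ref{sizes}), we have $\beta_i=b_i+O(\varepsilon)$.

\medskip

We now choose $u$. Consider the quartic form on $V(C)$
$$\Psi(u):=\varepsilon^2|P_Ru|^4-|P_Ru|^2\,|u-P_Ru|^2-\sum_{i=1}^n\left(|P_{B_i}P_Ru|^2-\beta_i|P_Ru|^2\right)^2.$$
It vanishes on the orthogonal complement of $R$. For the valuation of our cut, the only cluster containing $C^-$ is the one with space $Y$. So $\Psi$ vanishes on the spaces of all the other clusters. Each of the last $n$ terms is the square of a quadratic form on $R$ with trace zero and norm at most one, so that its gaussian mean is at most $2d$. Hence
$$\Ex\,\Psi(\gamma_Y)\geq\varepsilon^2d^2-d\Delta-2nd>0.$$
By Corollary \ref{design} ii/, there is a boundary vector $(C',u)$ of $C$ with $\Psi(u)>0$. We choose one for each outcome of the $n$ random cuts. It satisfies $|u-P_Ru|<\varepsilon$ and $\left||P_{B_i}P_Ru|^2-\beta_i|P_Ru|^2\right|<\varepsilon$. Therefore
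$$|P_{B_i}u|^2=b_i+O(\varepsilon),\qquad|P_{V(C_{i-1})}u|^2\leq1-\sum_{j<i}|P_{B_j}u|^2\leq\frac{b_i}{1-\tau}+O(n\varepsilon).$$
We have $b_i\geq\tau^n$, and $n\varepsilon=o(\tau^{n+1})$ by (\ref{sizes}). So for $1\leq i\leq n$,
$$|P_{B_i}u|\geq(1-\tau)\sqrt{b_i},\qquad|P_{V(C_{i-1})}u|\leq(1+\tau)\sqrt{b_i}.$$

\medskip

Finally fix $z\in V(C)$, and let $z_i$ be its projection on $V(C_i)$. Assume $|u-z|\leq\tau^{n+1}$. Since $\tau^{n+1}\leq\tau\sqrt{b_i}$, we have for every $1\leq i\leq n$
$$z_{i-1}\neq0,\qquad|P_{B_i}z_{i-1}|^2\geq\left(\frac{1-2\tau}{1+2\tau}\right)^2|z_{i-1}|^2\geq(1-\kappa)|z_{i-1}|^2.$$
The vector $z_{i-1}$ depends only on the first $i-1$ cuts. Given these cuts, the event above has probability at most $e^{-\kappa G}$ by Lemma \ref{erosion} ii/. Multiplying over $i$ gives the result.
\end{proof}

It remains to put many such vectors in one limb.

\begin{proposition}
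\label{many}
There is an absolute constant $c>0$ such that the cuts of $C_*$, for all choices of the base point, have at least $\exp(cAG^2)$ distinct spaces.
\end{proposition}

\begin{proof}
Set
$$t:=\left\lfloor\frac{\kappa\rho G}{18\log(1/\tau)}\right\rfloor,$$
and note that $\omega\leq t$. By Lemma \ref{defect} i/, any component $C'$ of a reduction of $C_*$ with $m(C')\geq m(C_*)-2t$ satisfies
\begin{equation}
\label{large}
N(C')\geq G-\frac{3t}{\rho}\geq\frac G2.
\end{equation}

We construct random cuts of $C_*$, with spaces $Y_1\subset\dots\subset Y_t$ and top components $C_j^+$ such that $m(C_j^+)\geq m(C_*)-2j$. We start from $Y_0=0$ and $C_0^+=C_*$. At step $j$ we have $\delta(C_{j-1}^+)\leq\omega$ by Lemma \ref{defect} ii/, since $C_{j-1}^+$ is $C_*$ or comes from a single cut of $C_*$. With (\ref{large}), this allows us to apply Proposition \ref{spread}, and we get a random boundary vector $(C',u_j)$ of $C_{j-1}^+$.

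In the composite reduction of $C_*$, each of $Y_{j-1}$ and $u_j$ lies in the space of a limb of $C'$. By (\ref{large}) and (\ref{third}), we can choose a base point of $C_*$ for which $C'$ is the top component. We apply Lemma \ref{cut} i/ to the union of these limbs, with $h\leq2$. This gives a cut whose space $Y_j$ contains $Y_{j-1}$ and $u_j$, and such that
$$m(C_j^+)\geq m(C')-1=m(C_{j-1}^+)-2.$$

By (\ref{large}) we always have $\dim Y_t\leq3t/\rho$. Fix a subspace $Y\subset V(C_*)$ of dimension at most $3t/\rho$. The number of balls of radius $\tau^{n+1}$ needed to cover the unit sphere of $Y\cap V(C_{j-1}^+)$ is at most
$$\left(3\tau^{-n-1}\right)^{3t/\rho}\leq\tau^{-9nt/\rho}\leq e^{\kappa nG/2}.$$
So, given the first $j-1$ steps, the probability that $u_j\in Y$ is at most $e^{-\kappa nG/2}$. Since $Y_t$ contains all the $u_j$, we obtain
$$\Prob(Y_t=Y)\leq e^{-\kappa ntG/2}.$$
Thus $Y_t$ takes at least $e^{\kappa ntG/2}$ distinct values. As $\log(1/\tau)=O(\log(1/\rho))$, the definitions of $\kappa$, $n$ and $t$ give $\kappa ntG/2\geq cAG^2$.
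\end{proof}

The space of a cut is the space of a limb. If we take for $A$ a large enough multiple of $\log p$, Proposition \ref{many} contradicts Proposition \ref{count}. So the ratio $m(C)\lambda(N(C))/N(C)$ is bounded, and we have proved our main result.

\begin{theorem}
\label{mainth}
For every odd prime $p$ there is a constant $c_p$ such that, for all $g\geq3$, every irreducible component of the locus of smooth supersingular hyperelliptic curves of genus $g$ in characteristic $p$ has dimension at most
$$c_p\,\frac{g}{(\log\log g)^{1/6}}.$$
\end{theorem}

\section{An application to the first slope}

The hyperelliptic curves with positive first slope have $g-1$ moduli \cite{gp}. We show that the coefficient of $g$ tends to zero when the first slope is required to approach $\frac12$.

\begin{corollary}
\label{slope}
Let $p$ be an odd prime, and $0<\eta\leq1$. There exist $\epsilon>0$ and an integer $s$ such that, for all $g\geq 2$, the locus of curves in $\HH_g$ whose first Newton slope is at least $\frac12-\epsilon$ has dimension at most $\eta g+s$.
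\end{corollary}

\begin{proof}
By Theorem \ref{mainth}, there is an integer $s\geq2$ such that every supersingular curve with at least $s-1$ moduli has genus at least $s/\eta$. Set $\epsilon:=\eta/(2s)$. A curve of genus $h$ which is not supersingular has a first slope with denominator at most $h$, and this slope is at most $\frac12-\frac1{2h}$. So any curve with first slope at least $\frac12-\epsilon$ and with at least $s-1$ moduli has genus at least $s/\eta$, whether it is supersingular or not.

We show by induction on the genus that $m(C)\leq\eta g(C)+s$ when $C$ has first slope at least $\frac12-\epsilon$. We can assume $m(C)\geq s$. By Remark \ref{prank}, we can apply Lemma \ref{cut} i/ to the trivial valuation and two indices, and then Lemma \ref{cut} ii/. We get a cut with $m(C^+)=m(C)-s$ and $m(C^-)\geq s-1$. From Grothendieck's specialization theorem \cite{ka}, both components have first slope at least $\frac12-\epsilon$. Hence $g(C^-)\geq s/\eta$, and by induction
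$$m(C)=m(C^+)+s\leq\eta\left(g(C)-\frac s\eta\right)+2s=\eta g(C)+s.\qedhere$$
\end{proof}

\begin{remark}
The hypothesis $p\neq2$ is used in an essential way: it ensures that every component of a reduction has positive genus, and that its moduli are those of a supersingular curve. In characteristic $2$, the component $C^-$ of a cut could be a rational curve whose nodes carry the moduli, and the proof of Lemma \ref{defect} ii/ breaks down. We do not know whether Theorem \ref{mainth} holds for $p=2$, or more generally for Artin--Schreier curves.
\end{remark}

\end{document}
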